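\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\GL}{\mathrm{GL}_2^+(\mathbb{R})}

\begin{document}

\title{Primitive sections and a totally geodesic surface of type $F_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We carry the construction of flat coordinates for isomonodromic deformations of Okubo systems over to Teichm\"uller dynamics.
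From the Weyl group of type $F_4$ we obtain a totally geodesic surface in $\cM_{3,4}$ which does not come from a covering construction.
It follows that $\cM_{13}$ contains infinitely many geometrically primitive Teichm\"uller curves, a phenomenon known before only in genus $2$, $3$ and $4$.
The same method, applied to the group of type $H_3$, proves that the unfolding of the $(3,4,13)$ triangle has a four-dimensional orbit closure.
\end{abstract}

\section{Introduction}

In 1989, W. Veech \cite{Ve} showed that billiards in regular polygons give algebraic curves in the moduli space $\cM_g$ which are totally geodesic for the Teichm\"uller metric.
Such curves are called Teichm\"uller curves.
Each of them produces others by branched coverings, so one looks for the {\it geometrically primitive} ones, which do not arise in that way.
Infinitely many were found in genus $2$ by K. Calta \cite{Ca} and C. McMullen \cite{Mc1}, and in genus $3$ and $4$ by McMullen \cite{Mc2}.
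The series of I. Bouw and M. M\"oller \cite{BM} has unbounded genus, but only finitely many members in each genus.
The first nontrivial totally geodesic subvariety of dimension greater than one is a surface in $\cM_{1,3}$, discovered by McMullen, R. Mukamel and A. Wright \cite{MMW}.
With A. Eskin \cite{EMMW} they found two more, in $\cM_{1,4}$ and $\cM_{2,1}$.
All three are built from dihedral groups.
Finiteness and structure theorems are proved in \cite{EFW,Wr,AW}.
To our knowledge the following two questions have remained open (see the survey \cite{Mc3} for the known examples).
\begin{enumerate}
\item[(Q1)] Apart from these three surfaces and the moduli spaces themselves, is there a geometrically primitive totally geodesic subvariety of dimension greater than one?
\item[(Q2)] Is there a genus $g\geq 5$ for which $\cM_g$ contains infinitely many geometrically primitive Teichm\"uller curves?
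\end{enumerate}

Linear coordinates on a moduli space also appear in the theory of linear differential equations.
An {\it Okubo system} is a system
\begin{equation}\label{eq:okubo}
 (z-T)\frac{dY}{dz}=-B_\infty Y
\end{equation}
with constant matrices $T$ and $B_\infty$, where $T$ is diagonalizable.
M. Kato, T. Mano and J. Sekiguchi \cite{KMS} put a flat structure on its space of isomonodromic deformations, and H. Kawakami and Mano \cite{KM} extended this to non-diagonalizable $T$.
The idea in \cite{KM}, which follows C. Sabbah \cite[Chapter VII]{Sab}, is to single out one section by its behaviour at $z=\infty$.
If its leading coefficient is nonzero at every finite singular point, then it is a {\it primitive section}: its variation identifies the tangent bundle of the deformation space with a flat bundle.

In this paper we apply this idea to systems whose monodromy is a finite real reflection group of rank $n$.
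With $n$ finite singular points we recover the setting of \cite{KMS,KM}.
With $n+4$ points, the flat coordinates become the periods of a holomorphic $1$-form.
Under a numerical condition we then get a four-dimensional $\GL$-invariant variety (Theorem~\ref{thm:criterion}).
We realize the condition for the Weyl group of type $F_4$ by an explicit pencil of quartic polynomials.
This answers both questions affirmatively: there is a geometrically primitive totally geodesic surface in $\cM_{3,4}$ (Theorem~\ref{thm:F4}), and every real quadratic field is the trace field of a geometrically primitive Teichm\"uller curve in $\cM_{13}$ (Corollary~\ref{cor:curves}).
We obtain no example of dimension three or more.
As a second application, we prove that the unfolding of the $(3,4,13)$ triangle has a four-dimensional orbit closure (Theorem~\ref{thm:H3}), as V. Delecroix, J. R\"uth and Wright \cite{DRW} predicted from computations.

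The strategy of confining periods to a real subspace and then counting dimensions is due to \cite{MMW,EMMW}.
So are the deductions of total geodesy and of Teichm\"uller curves, the latter going back to \cite{Mc1,Mc2}.
P. Apisa \cite{Ap} has formulated the strategy for Hurwitz spaces of Galois covers, inspired by work of Delecroix, R\"uth and Wright.
Their work may well contain a construction of the variety in Theorem~\ref{thm:H3}, and we claim no priority for that theorem.
Our main contribution is the variety of type $F_4$.

The sections are arranged in the following way.
In Section~\ref{sec:okubo} we describe primitive sections for systems with reflection monodromy, and recall how they give flat coordinates.
In Section~\ref{subsec:review} we state the facts about translation surfaces that we use, and in Section~\ref{subsec:linear} we prove the general criterion.
Section~\ref{sec:F4} treats the group $F_4$.
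Section~\ref{sec:H3} treats the group $H_3$, by gluing three Okubo systems with their flat coordinates as parameters.
Appendix~\ref{app:inv} proves a lemma on the invariants of $W(F_4)$, and Appendix~\ref{app:cyl} contains a cylinder computation used in Section~\ref{sec:H3}.

\section{Okubo system with reflection monodromy}\label{sec:okubo}

Let $W$ be a finite irreducible reflection group of a Euclidean space $V_\R$ of dimension $n$.
We put $V=V_\R\otimes\C$ and extend the inner product $(\ ,\ )$ bilinearly.
We consider Galois covers $\pi:C\to\PP^1$ with group $W$ under the following assumptions.
\begin{enumerate}
\item[(A1)] $C$ is connected, and $\pi$ is branched at distinct points $u_1,\dots,u_r\in\C$ and at $\infty$.
\item[(A2)] The monodromy at $u_i$ is a reflection, with root $\beta_i$.
\item[(A3)] The monodromy $w$ along a large positively oriented circle has no eigenvalue $1$.
We choose a basis of $V$ with $w\e_l=e^{-2\pi i\lambda_l}\e_l$ and $0<\lambda_l<1$.
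\end{enumerate}
The isomonodromic deformations of $\pi$ form a Hurwitz space.
It is algebraic, has local coordinates $u_1,\dots,u_r$, and carries a family of covers locally in the \'etale topology.

An equivariant $V$-valued form on $C$ is the same as a multivalued $V$-valued form on the $z$-line with the monodromy of $\pi$.
The holomorphic ones are the sections of a vector bundle $\cE=(\pi_*\Omega^1_C\otimes V)^W$ of rank $n$ on $\PP^1$.
Its local sections are
\begin{align}
 &\bigl(\psi(z)(z-u_i)^{-1/2}\beta_i+b(z)\bigr)\,dz &&\text{near } u_i,\label{eq:finite}\\
 &\sum_{l=1}^n\psi_l(z)\,z^{-\lambda_l-1}\e_l\,dz &&\text{near }\infty,\label{eq:infinity}
\end{align}
where $\psi$, $b$ and $\psi_l$ are holomorphic at the point in question and $(b,\beta_i)=0$.

\begin{definition}
A section of $\cE$ over $\C$ is {\it primitive} if $\psi(u_i)\neq0$ in (\ref{eq:finite}) for every $i$.
\end{definition}

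This notion is unrelated to geometric primitivity.
For a nonzero equivariant form or cohomology class $\Omega$, we will often use that
\begin{equation}\label{eq:irr}
 (v,\Omega)\neq0\quad\text{for every } v\in V\setminus\{0\}.
\end{equation}
Indeed, the vectors with $(v,\Omega)=0$ form a proper $W$-invariant subspace.

\begin{lemma}\label{lem:dim}
The space $H=H^1(C,V)^W$ has dimension $r-n$.
Moreover $\dim H^0(\cE)=(r-n)/2$ and $H^1(\cE)=0$.
\end{lemma}

\begin{proof}
The sheaf $(\pi_*V)^W$ has generic rank $n$, and its stalks have dimension $n-1$ at $u_i$ and $0$ at $\infty$.
Its Euler characteristic is therefore $2n-r-n$.
Its $H^0$ and $H^2$, as well as $H^1(\cE)$, are isomorphic to $V^W=0$.
Since $V$ is real, $H$ is the direct sum of $H^0(\cE)$ and its complex conjugate.
\end{proof}

The next lemma is the flat coordinate theorem of \cite{KMS} and \cite[Section 3.2]{KM} in our situation.
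We include a proof to fix the normalizations.

\begin{lemma}\label{lem:okubo}
Suppose $r=n$ and put $B_\infty=\mathrm{diag}(\lambda_1,\dots,\lambda_n)$.
\begin{enumerate}
\item[{\rm (i)}] There is a unique frame $Y_1dz,\dots,Y_ndz$ of $\cE$ over $\C$ such that, near $\infty$,
\[
 Y_k=\sum_l G_{kl}(z)\,z^{-\lambda_l}\e_l,\qquad G=I+\sum_{j\geq1}G^{(j)}z^{-j}.
\]
It satisfies an Okubo system $(\ref{eq:okubo})$.
Multiplying all $u_i$ by $\varepsilon$ multiplies $G^{(j)}_{kl}$ by $\varepsilon^{j+\lambda_l-\lambda_k}$.
\item[{\rm (ii)}] If $Y_1dz$ is primitive, then the functions $t_l=G^{(1)}_{1l}$ are local coordinates on the Hurwitz space.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dim}, $\cE$ has no cohomology.
So $\cE(\infty)$ is trivial, and (\ref{eq:infinity}) gives the frame.
The scaling rule follows from uniqueness.

Let $Y$ be the matrix with rows $Y_k$.
By (\ref{eq:finite}) and the normalization at $\infty$,
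\[
 \frac{\partial Y}{\partial z}=\sum_i\frac{A_i}{z-u_i}Y,\qquad
 \frac{\partial Y}{\partial u_i}=-\frac{A_i}{z-u_i}Y,
\]
where each $A_i$ has rank one and $\sum A_i=-B_\infty$.
The $n$ matrices $E_i=-A_iB_\infty^{-1}$ have rank one and sum $I$, so they are complementary projectors.
This gives (\ref{eq:okubo}) with $T=\sum u_iE_i$.

The second equation gives $\partial G^{(1)}/\partial u_i=-A_i$.
Primitivity means that the first row of each $A_i$ is nonzero.
These $n$ rows are independent because $\sum A_i$ is invertible.
\end{proof}

\section{Invariant subvarieties}

\subsection{Review on translation surfaces}\label{subsec:review}

A translation surface is a compact Riemann surface $X$ with a holomorphic form $\omega\neq0$.
Those with zeros of orders $m_1,\dots,m_k$ form a stratum $\mathcal{H}_g(m_1,\dots,m_k)$.
If $\Sigma$ is the set of zeros, the class $[\omega]\in H^1(X,\Sigma;\C)$ gives local coordinates on the stratum.
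The group $\GL$ acts linearly on its real and imaginary parts.
For a stratum of quadratic differentials one uses the anti-invariant cohomology of the canonical double cover.
We pass to finite covers whenever orbifold points matter.

An {\it invariant subvariety} is an irreducible closed algebraic subvariety of a stratum which is locally a finite union of linear subspaces defined over $\R$.
It is preserved by $\GL$.
We use the following results.
\begin{enumerate}
\item[(F1)] Every orbit closure is an invariant subvariety \cite{EMM,Fi}.
The image of its tangent space in $H^1(X,\C)$ is symplectic \cite{AEM}.
\item[(F2)] An orbit is closed if and only if its stabilizer in $\mathrm{SL}_2(\R)$ is a lattice (Smillie, see \cite{SW}).
In that case it projects to a Teichm\"uller curve, and parallel cylinders have commensurable moduli \cite{Ve}.
\end{enumerate}
The trace field of such a curve is the field of definition of the plane spanned by $[\mathrm{Re}\,\omega]$ and $[\mathrm{Im}\,\omega]$.
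We call $(X,\omega)$, and the curve it generates, {\it geometrically primitive} if $\omega$ is not the pullback of a holomorphic form under a map $X\to X'$ of degree greater than one.

We write $\cM_{g,k}$ for the moduli space of curves with $k$ unordered marked points.
A subvariety $F\subset\cM_{g,k}$ is {\it totally geodesic} if it contains every Teichm\"uller disc tangent to it at a smooth point.
It is {\it geometrically primitive} if the quadratic differential generating a very general such disc has a pole at every marked point and is not a pullback under a map of degree greater than one.
Such a subvariety is not obtained from any other by a covering construction.

\subsection{Linear structure on the space of isomonodromic deformations}\label{subsec:linear}

From now on $r=n+4$, so that $\dim H=4$ and $\dim H^0(\cE)=2$.
Let $\cZ$ be the space of pairs $(\pi,\Omega)$, where $\Omega$ is a nonzero global section of $\cE$ which vanishes at $\infty$.
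It is defined by $n$ equations in a bundle of rank two over the Hurwitz space.
Hence
\begin{equation}\label{eq:lower}
 \dim\cZ\geq r+2-n=6\quad\text{at every point of }\cZ.
\end{equation}
For $(\pi,\Omega)\in\cZ$, the sections $\Omega$ and $z\Omega$ form a basis of $H^0(\cE)$.

Fix a nonzero $v\in V_\R$, with orbit $O$ and stabilizer $W_v$, and put
\[
 X=C/W_v,\qquad \omega=(v,\Omega).
\]
The sheets of $X\to\PP^1$ correspond to the vectors $v'\in O$, and the branches of $\omega$ are the forms $(v',\Omega)$.
Let $\rho_i$ be the proportion of vectors of $O$ not orthogonal to $\beta_i$.
Let $\lambda(v')$ be the least $\lambda_l$ with $(v',\e_l)\neq0$.
We add one assumption:
\begin{enumerate}
\item[(A4)] $\displaystyle\frac12\sum_{i=1}^r\rho_i=2+\frac1{|O|}\sum_{v'\in O}\lambda(v').$
\end{enumerate}

\begin{lemma}\label{lem:zeros}
Let $(\pi,\Omega)\in\cZ$.
Then $\Omega$ is primitive, and the zeros of $\omega$ are exactly the points of $X$ over $\infty$.
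At the point given by a $w$-orbit of length $m$ through $v'$, the order of $\omega$ is $m(1+\lambda(v'))-1$.
\end{lemma}

\begin{proof}
The product $\prod_{v'\in O}(v',\Omega/dz)$ is a rational function of $z$, nonzero by (\ref{eq:irr}).
At $u_i$, a factor has order at least $-1/2$ if $(v',\beta_i)\neq0$, and at least $0$ otherwise.
At other finite points it has order at least $0$, and at $\infty$ at least $2+\lambda(v')$.
By (A4) all these lower bounds add up to zero, so each is attained.

In particular $\Omega$ is primitive.
The sheets with order $-1/2$ at $u_i$ are precisely those where $X\to\PP^1$ is ramified.
Thus $\omega$ has no zero over $\C$.
The orders over $\infty$ are read off in the coordinate $z^{-1/m}$.
\end{proof}

\begin{lemma}\label{lem:period}
The space $\cZ$ is smooth of dimension $6$, and the locally defined period map $\cZ\to H$, $(\pi,\Omega)\mapsto[\Omega]$, is a submersion.
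\end{lemma}

\begin{proof}
Take a Zariski tangent vector.
Let $\dot u_i$ be the variation of $u_i$, and let $\dot\Omega$ be the variation of $\Omega$ at fixed $z$.
Then $\dot\Omega$ is an equivariant form of the second kind on $C$, and its class is the variation of $[\Omega]$.
Its polar part at $u_i$ is
\[
 \tfrac12\,\dot u_i\,\psi(u_i)(z-u_i)^{-3/2}\beta_i\,dz .
\]
Since $\Omega$ is primitive, $\dot\Omega$ determines the tangent vector.

Suppose $[\dot\Omega]=0$.
Then $\dot\Omega=d\varphi$ with $\varphi$ meromorphic, and by averaging we may take $\varphi$ equivariant.
It is $O(|z-u_i|^{-1/2})$ at $u_i$, and it vanishes over $\infty$ by (A3).
The vector is tangent to $\cZ$, so the $\e_l$-component of $\dot\Omega/dz$ is $O(z^{-2-\lambda_l})$.
That of $\varphi$ is therefore $O(z^{-1-\lambda_l})$.
By (\ref{eq:finite}) and (\ref{eq:infinity}), $\varphi\,dz\in H^0(\cE)$.

Hence the differential of the period map has a kernel of dimension at most $2$.
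Its target has dimension $4$, so (\ref{eq:lower}) gives both assertions.
\end{proof}

By (A3), $H^0(\pi^{-1}(\infty),V)^W=0$.
Consequently $H=H^1(C,\pi^{-1}(\infty);V)^W$, and pairing with $v$ defines a map
\[
 j:H\longrightarrow H^1(X,\Sigma;\C),\qquad j[\Omega]=[\omega].
\]
It is locally constant and defined over $\R$.
By (\ref{eq:irr}) it is injective, even after projection to $H^1(X,\C)$.
We also regard $j(H)$ as a subspace of $H^1(X,\C)$.

\begin{theorem}\label{thm:criterion}
Assume {\rm (A1)--(A4)} with $r=n+4$, and let $\cZ^\circ$ be an irreducible component of $\cZ$.
Let $\cN$ be the closure, in its stratum, of the set of surfaces $(X,\omega)$ given by $\cZ^\circ$.
\begin{enumerate}
\item[{\rm (i)}] $\cN$ is a four-dimensional invariant subvariety with tangent space $j(H)$.
Each orbit in $\cN$ is closed or dense.
\item[{\rm (ii)}] Take a point of $\cZ^\circ$ such that every rational subspace of $H^1(X,\C)$ containing $[\omega]$ contains $j(H)$.
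Then $(X,\omega)$ is geometrically primitive.
This applies to a very general point.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:zeros}, $\cZ^\circ$ maps algebraically to a single stratum.
By Lemma~\ref{lem:period}, small open sets of $\cZ^\circ$ map onto open subsets of $j(H)$.
The image is constructible, so $\cN$ is an irreducible variety of dimension four.
Every local branch of $\cN$ contains a point of the image at which $\cN$ is smooth.
The branch therefore contains an open subset of one of the subspaces $j(H)$, and coincides with that subspace.

The tangent space of an orbit closure in $\cN$ injects into $H^1(X,\C)$.
By (F1) its dimension is $2$ or $4$.
This proves (i).

For (ii), suppose that $\omega$ is pulled back under $\phi:X\to X'$.
The rational subspace $\phi^*H^1(X',\C)$ contains $[\omega]$, hence contains $[z\omega]\in j(H)$.
So the holomorphic form $z\omega$ is a pullback too.
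Then $z$ and $\omega/dz$ are functions on $X'$.
They generate the function field of $X$, because the branches $(v',\Omega)$ are distinct by (\ref{eq:irr}).
Thus $\deg\phi=1$.
The hypothesis holds whenever $[\Omega]$ avoids countably many proper subspaces of $H$.
\end{proof}

\begin{remark}
For $w=-1$, condition (A4) reads $\sum\rho_i=5$.
It holds for the dihedral groups of orders $12$, $16$ and $20$, with $v$ a suitable root and the six reflections divided between the two classes as $3+3$, $4+2$ and $5+1$.
The differentials $\omega^2$ on $X/\{\pm1\}$ then lie over $\cM_{1,3}$, $\cM_{1,4}$ and $\cM_{2,1}$, as in \cite{MMW,EMMW}.
In general (A4) does not tell whether $\cZ$ is nonempty.
That is the task of the next two sections.
\end{remark}

\section{Totally geodesic surface of type $F_4$}\label{sec:F4}

Let $W=W(F_4)$ act on $V=\C^4$.
As linear forms, the short roots are $\pm x_k$ and $\frac12(\pm x_1\pm x_2\pm x_3\pm x_4)$, and the long roots are $\pm x_k\pm x_l$.
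Let $p_1,\dots,p_4$ be the elementary symmetric functions of $y_k=x_k^2$, and put
\begin{gather*}
 a_1=-a_2=2x_1x_2x_3x_4,\qquad a_3=p_2-\tfrac14p_1^2,\\
 b_1=y_1y_2+y_3y_4,\qquad b_2=y_1y_3+y_2y_4,\qquad b_3=y_1y_4+y_2y_3.
\end{gather*}
We attach three polynomials in $\xi$ to $x\in V$:
\begin{equation}\label{eq:triple}
 f=\prod_i(\xi-a_i),\qquad g=\prod_j(\xi-b_j),\qquad \ell=\tfrac12p_1\xi-p_3.
\end{equation}
Let $\mathcal{B}\cong\C^4$ be the space of triples $(f,g,\ell)$, with $f,g$ monic cubics, $\deg\ell\leq1$ and $f-g=\ell^2$, modulo translation of $\xi$.

\begin{lemma}\label{lem:inv}
Formula $(\ref{eq:triple})$ defines an isomorphism $V/W\to\mathcal{B}$.
A vector lies on no mirror if and only if $f$ and $g$ each have three distinct roots.
Up to a common translation, a short reflection transposes two of the $a_i$ and fixes the $b_j$, and a long reflection transposes two of the $b_j$ and fixes the $a_i$.
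\end{lemma}

\begin{proof}
See Appendix~\ref{app:inv}.
\end{proof}

We now write down curves in $\mathcal{B}$.
For $\sigma\neq\tau$ with $\sigma^3\neq1$ and $\tau^3\neq1$, put
\[
 P=z^4+2z-\sigma(2z^3+1),\qquad Q=z^4+2z-\tau(2z^3+1).
\]
Expanding gives
\begin{equation}\label{eq:wronskian}
 P'Q-PQ'=2(\sigma-\tau)(z^3-1)^2,\qquad P'''Q-PQ'''=36(\sigma-\tau)z^4.
\end{equation}
If $z^3=1$, then $P=3(z-\sigma)\neq0$, and likewise $Q\neq0$.
So the first identity shows that $PQ$ has eight distinct roots.
Define
\begin{align*}
 f_z&=\xi^3+3P'Q\,\xi^2+4PP''Q^2\,\xi+\tfrac83P^2P'''Q^3,\\
 g_z&=\xi^3+3Q'P\,\xi^2+4QQ''P^2\,\xi+\tfrac83Q^2Q'''P^3,\\
 \ell_z&=\sqrt{6(\sigma-\tau)}\,\bigl((z^3-1)\xi+4z^2PQ\bigr).
\end{align*}
The identities (\ref{eq:wronskian}), with the derivative of the first, give $f_z-g_z=\ell_z^2$.
By Lemma~\ref{lem:inv}, this triple defines a multivalued algebraic function $x(z)\in V$.

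By Taylor's formula, the roots of $f_z$ are $4P(z)Q(z)/(s-z)$, where $s$ runs over the roots of the cubic
\begin{equation}\label{eq:polar}
 4P(s)+(z-s)P'(s)=(4z-2\sigma)s^3-6\sigma zs^2+6s+2z-4\sigma.
\end{equation}
This cubic has discriminant $1728(\sigma^3-1)P(z)$.
The same holds with $P$ and $Q$ exchanged.
Up to nonzero constants we therefore have
\begin{equation}\label{eq:disc}
 \mathrm{disc}\,f_z=P^3Q^6,\qquad \mathrm{disc}\,g_z=P^6Q^3.
\end{equation}

\begin{lemma}\label{lem:local}
The function $x(z)$ has the following local behaviour.
\begin{enumerate}
\item[{\rm (i)}] Where $PQ\neq0$, it is holomorphic and lies on no mirror.
The same holds for $z^{-3/2}x(z)$ at $\infty$.
\item[{\rm (ii)}] At a root of $PQ$ it is bounded, and its monodromy is $-s_\beta$ for a reflection $s_\beta$.
The root $\beta$ is short at the zeros of $P$ and long at the zeros of $Q$.
\end{enumerate}
\end{lemma}

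\begin{proof}
At finite points, (i) follows from (\ref{eq:disc}).
As $z\to\infty$, the roots $s$ of (\ref{eq:polar}) tend to the three distinct roots of $P'$, and
\[
 z^{-6}\Bigl(\frac{4PQ}{s-z}+\frac{4PQ}{z}\Bigr)=-4s+O(1/z).
\]
The same translation works for $g_z$.
So the image of $z^{-3/2}x$ in $\mathcal{B}$ is holomorphic at $\infty$, and both of its cubics have distinct roots there.
This proves (i).

Let $u$ be a root of $PQ$.
All orders below refer to $\epsilon=z-u$.
The function $x$ is bounded because $V\to V/W$ is finite, and $p_1$ is a unit because $u^3\neq1$.

Suppose $P(u)=0$.
From the coefficients of $g_z$ and (\ref{eq:disc}), its roots are $O(\epsilon)$ and their differences have order $1$.
Likewise $f_z$ has one unit root, and two roots which are $O(\epsilon)$ and whose difference has order $3/2$.
Choose the branch of $x$ for which the unit root is $a_3$.
The translation making $a_1+a_2=0$ is holomorphic and $O(\epsilon)$, so the $p_k$ are holomorphic.
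Now
\[
 \mathrm{ord}\,p_4=3,\qquad p_2=b_1+b_2+b_3=O(\epsilon),\qquad p_3^2=f(0)-g(0)=O(\epsilon^3).
\]
Thus $p_3=O(\epsilon^2)$.
By the Newton polygon of $\prod(y-y_k)$, we may number the roots so that $y_1$ is a unit and $y_2,y_3,y_4$ have order $1$.
Since $b_1-b_2=(y_1-y_4)(y_2-y_3)$ and its analogues have order $1$, the last three have distinct leading coefficients.
Hence all $y_k$ are holomorphic.
The monodromy is $x\mapsto(x_1,-x_2,-x_3,-x_4)$, which is minus a short reflection.

Suppose $Q(u)=0$.
The roles of $f_z$ and $g_z$ are exchanged, so the $a_i$ and $p_k$ are holomorphic.
We have $\mathrm{ord}\,p_4=2$, $p_3=-\ell(0)=O(\epsilon)$ and $p_2-p_1^2/4=O(\epsilon)$.
Thus we may assume that $y_1$ and $y_2$ tend to $p_1(u)/2$, while $y_3$ and $y_4$ have order $1$.
The difference
\[
 b_2-b_3=(y_1-y_2)(y_3-y_4)
\]
has order $3/2$.
Its factors have orders at least $1/2$ and $1$, so these are their exact orders.
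Hence $y_1$ and $y_2$ are interchanged around $u$, and $y_3,y_4$ are holomorphic.
Choosing signs with $x_1(u)=x_2(u)$, we find the monodromy $x\mapsto(x_2,x_1,-x_3,-x_4)$.
This is minus a long reflection.
\end{proof}

For a linear function $L(z)$ whose zero $z_0$ is not a root of $PQ$, put
\begin{equation}\label{eq:Omega}
 \Omega=\sqrt{\frac{L(z)}{P(z)Q(z)}}\;x(z)\,dz.
\end{equation}

\begin{proposition}\label{prop:F4}
After a M\"obius transformation sending $z_0$ to $\infty$, the form $(\ref{eq:Omega})$ defines a point of $\cZ$.
Here $w=-1$, there are four short and four long reflections, and {\rm (A4)} holds for a short root $v$.
These points are dense in a component of $\cZ$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:local}, the monodromy of $\Omega$ is $s_\beta$ at the eight roots of $PQ$, is $-1$ at $z_0$, and is trivial elsewhere.
Moreover $\Omega/dz$ is $O(|z-u|^{-1/2})$ at a root $u$, is $O(|z-z_0|^{1/2})$ at $z_0$, and is $O(z^{-2})$ at $\infty$.
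So $\Omega$ is a section of $\cE$ vanishing at $z_0$.

We check that the monodromy group $G$ is all of $W$.
It is generated by the eight reflections and contains $-1$.
The cubic (\ref{eq:polar}) is irreducible over $\C(z)$, being linear in $z$ with coprime coefficients.
So $G$ permutes the $a_i$ transitively, and likewise the $b_j$.
By Lemma~\ref{lem:inv}, its root system contains both a short and a long system of type $A_2$.
The only such subsystems of $F_4$ are $A_2\times A_2$ and $F_4$.
The Weyl group of the first does not contain $-1$, so $G=W$.

Of the $24$ short roots, $18$ are not orthogonal to a given short root, and $12$ are not orthogonal to a given long root.
Hence $\sum\rho_i=4\cdot\frac34+4\cdot\frac12=5$, which is (A4).

Finally, by (\ref{eq:wronskian}) the critical points of $P/Q$ are the cube roots of unity.
A M\"obius transformation carrying the roots of one pair $(P,Q)$ to those of another must permute these three points.
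So the map to $\cZ$ from the choices of $\sigma$, $\tau$, $L$ and the transformation has finite fibres.
These choices form an irreducible variety of dimension $2+2+2=6$.
The last assertion now follows from Lemma~\ref{lem:period}.
\end{proof}

Let $\bar X=\bar X_{\sigma,\tau}$ be the Riemann surface of the algebraic function $x_1(z)^2$.
It equals $X/\{\pm1\}$, has degree $12$ over the $z$-line, and does not depend on $L$.
The square of $\omega$ descends to the quadratic differential
\begin{equation}\label{eq:q}
 q_L=\frac{L(z)\,x_1(z)^2}{P(z)Q(z)}\,dz^2
\end{equation}
on $\bar X$.
By Lemma~\ref{lem:zeros}, $\omega$ has twelve double zeros, so $X$ has genus $13$.
The involution $-1$ fixes these zeros.
Its other fixed points are given by the orbits $\{\pm\beta\}$ of the short reflections, one over each root of $P$.
Thus $q_L$ has twelve simple zeros and four simple poles, and $\bar X$ has genus $3$.
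We mark the four poles, which do not depend on $L$.

\begin{theorem}\label{thm:F4}
The closure $F\subset\cM_{3,4}$ of the family $\{\bar X_{\sigma,\tau}\}$ is a geometrically primitive totally geodesic surface.
The closure $\cN\subset\mathcal{H}_{13}(2^{12})$ of the corresponding family $\{(X,\omega)\}$ is a four-dimensional invariant subvariety whose tangent space is defined over $\Q$.
\end{theorem}

\begin{proof}
The statement on $\cN$ follows from Theorem~\ref{thm:criterion} and Proposition~\ref{prop:F4}, since $V$ and $v$ are rational.
The subspace $j(H)$ is anti-invariant under $-1$.
So the proof of Theorem~\ref{thm:criterion}(i) also shows that the closure of the family $\{(\bar X,q_L)\}$ in its stratum is $\GL$-invariant.
The Teichm\"uller disc of $q_L$ therefore lies in $F$.
By continuity this holds for every nonzero polynomial $L$ of degree at most one.

The variety $F$ is irreducible and $\dim F\leq2$.
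Let $\bar X_{\sigma,\tau}$ be a smooth point of it.
Sending $q_L$ to the tangent line of its disc gives a continuous injection $\PP^1\to\PP(T_{\bar X}F)$.
Hence $\dim F=2$, and the injection is onto by invariance of domain.
So $F$ contains every disc tangent to it at such a point, and by continuity at every smooth point.

Suppose that $q_L$ is pulled back under a map of degree $d$.
As $q_L$ is not a square, the map lifts to canonical double covers, and $\omega$ is pulled back under a map of degree $d$.
For a very general member, Theorem~\ref{thm:criterion}(ii) gives $d=1$.
\end{proof}

\begin{corollary}\label{cor:curves}
Every real quadratic field is the trace field of a geometrically primitive Teichm\"uller curve in $\cM_{13}$.
In particular there are infinitely many such curves.
\end{corollary}

\begin{proof}
Let $K=\Q(\sqrt d)$.
The rational sub-Hodge structure $j(H)$ of $H^1(X,\C)$ is symplectic of dimension four.
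Consider the real symplectic planes $S$ in $j(H)$ which are defined over $K$ and whose Galois conjugate $S'$ is orthogonal to $S$.
One of them is obtained by identifying $j(H)_\Q$ with $K^2$, equipped with the trace of the determinant.
They are dense among symplectic planes, since $\mathrm{Sp}_4(\Q)$ is dense in $\mathrm{Sp}_4(\R)$.
By Lemma~\ref{lem:period}, there is a point of $\cZ^\circ$ for which $[\mathrm{Re}\,\omega]$ and $[\mathrm{Im}\,\omega]$ span such a plane $S$.
A rational subspace containing $[\omega]$ contains $S\oplus S'$.
So $(X,\omega)$ is geometrically primitive by Theorem~\ref{thm:criterion}(ii).

Let $\Theta$ act by $\sqrt d$ on $S$, by $-\sqrt d$ on $S'$, and by $0$ on $j(H)^\perp$.
It is rational and self-adjoint, and we replace it by an integral multiple.
The tangent space of $\cN$ is a sub-Hodge structure on a dense subset, hence everywhere.
Along the orbit of $(X,\omega)$, the plane $S$ remains spanned by the real and imaginary parts of the form.
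So $\Theta$ remains an endomorphism of the Jacobian, and its Hodge norm is constant.

Near a given point of $\cN$, only finitely many integral endomorphisms can have this norm.
The orbit therefore lies locally in finitely many two-dimensional subspaces of the branches of $\cN$.
By Theorem~\ref{thm:criterion}(i) it is closed.
By (F2) it gives a Teichm\"uller curve, whose trace field is $K$.
\end{proof}

\section{Orbit closure of type $H_3$}\label{sec:H3}

Let $W=W(H_3)$, and let $O$ be the set of twelve vertices of the icosahedron.
Let $c=s_1s_2s_3$ be a Coxeter element, with $s_1s_2$ of order $3$.
It has eigenvalues $\zeta,-1,\zeta^{-1}$ on a basis $\e_1,\e_2,\e_3$, where $\zeta=e^{2\pi i/10}$.
Two vertices lie on the axis $\C\e_2$, and $c$ permutes the other ten cyclically.

We look for covers with seven reflections and $w=c^7$.
The exponents in (A3) are then $\frac3{10},\frac12,\frac7{10}$.
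Each mirror contains four vertices, so $\rho_i=\frac23$.
The mean of $\lambda(v')$ is $\frac1{12}(10\cdot\frac3{10}+2\cdot\frac12)=\frac13$.
Thus (A4) holds, and Lemma~\ref{lem:zeros} gives the stratum $\mathcal{H}_8(12,2)$.

Let $X_0$ be the cyclic cover of degree ten on which
\[
 \omega_0=z^{-7/10}(z^2-1)^{-4/5}dz
\]
is single-valued.
Then $(X_0,\omega_0)\in\mathcal{H}_8(12,2)$.
In the variable $s=z^2$ we have $2\omega_0=s^{3/20-1}(s-1)^{4/20-1}ds$.
By the Schwarz--Christoffel formula, this surface is the unfolding of the triangle with angles $\frac{3\pi}{20},\frac{4\pi}{20},\frac{13\pi}{20}$.
We will replace its branch points $0,\pm1$ by small copies of the following Okubo systems.

\begin{lemma}\label{lem:models}
In the notation of Lemma~$\ref{lem:okubo}$, the following hold.
\begin{enumerate}
\item[{\rm (i)}] There is a $W$-cover with three reflections and monodromy $c^3$ along a large circle, for which $Y_1dz$ is primitive and $t_2=0$.
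Its exponents are $\frac7{10},\frac12,\frac3{10}$.
\item[{\rm (ii)}] Consider the dihedral group of order ten acting on $\C\e_1\oplus\C\e_3$.
A cover with two reflections of product $c^2$ has exponents $\frac45,\frac15$, and its coordinate $t_3=G^{(1)}_{13}$ is nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take the cover with monodromy $s_1s_2$ at $0$ and $s_3$ at $1$, and pull it back by $z\mapsto z^3$.
The result is branched at the cube roots of unity and at $\infty$.
It is connected, since $W$ has no quotient of order three.
The symmetry $Y(z)\mapsto c^{-1}Y(e^{2\pi i/3}z)$ multiplies $z^{-\lambda_l-j}\e_l$ by $e^{-2\pi i(l+j)/3}$.
By uniqueness $Y_1$ is an eigenvector.
So it only contains terms with $l+j\equiv1 \pmod 3$, and $t_2=0$.
By the same symmetry, $Y_1$ has a pole at all three finite branch points or at none.
In the latter case it would be a nonzero holomorphic function on $C$ vanishing over $\infty$, which is impossible.

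(ii) The rational function $(Y_1,Y_1)$ is a nonzero multiple of the product of the two components of $Y_1$.
It is nonzero by (\ref{eq:irr}) and has at most two poles, both simple.
If $t_3=0$, it would be $O(z^{-4/5-11/5})=O(z^{-3})$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:glue}
There are points of $\cZ$ for which $(X,\omega)$ converges to $(X_0,\omega_0)$.
\end{proposition}

\begin{proof}
Let $\Delta_p$ be the disc of radius $1/3$ about $p\in\{0,\pm1\}$.
Outside these discs, take the cover with monodromy $c^3$ around $\Delta_0$ and $c^2$ around $\Delta_{\pm1}$.
Its equivariant forms are $\Omega=\sum h_l\eta_l$ with $h=(h_1,h_2,h_3)$ single-valued, where
\[
 \eta_1=\omega_0\e_1,\qquad \eta_2=z^{-1/2}\e_2\,dz,\qquad \eta_3=z^{-3/10}(z^2-1)^{-1/5}\e_3\,dz.
\]
Such a form is a section of $\cE$ vanishing at $\infty$ exactly when
\begin{equation}\label{eq:decay}
 h_1=O(1),\qquad h_2=O(z^{-2}),\qquad h_3=O(z^{-2}).
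\end{equation}

Let $\delta>0$ be small.
In $\Delta_0$, insert a deformation of model (i) with branch points $\delta^5u_i$, where $u=(u_i)$ is near the cube roots of unity.
In $\Delta_{\pm1}$, insert model (ii) with its branch points displaced from the centre by $(\delta^3b_\pm)^{5/2}$ and its negative.
Here $b_\pm$ range over small discs not containing $0$.
We complete the frame of model (ii) by $\e_2\,dz$, with exponent $0$.
The glued cover satisfies (A1)--(A4).

Let $G_p$ be the matrix of Lemma~\ref{lem:okubo} for the model in $\Delta_p$, with exponents $\lambda_{p,l}$.
Write $\eta_l=d_{p,l}(z)(z-p)^{-\lambda_{p,l}}\e_l\,dz$.
The matrix $D_p=\mathrm{diag}(d_{p,l})$ is holomorphic and invertible near $\bar\Delta_p$.
Put $N_p=I-D_pG_p^{-1}D_p^{-1}$.
Then $\Omega$ extends to a section of $\cE$ over $\Delta_p$ if and only if $h(I-N_p)$ extends holomorphically to $\Delta_p$.
With $h(\infty)=(1,0,0)$, these three conditions are equivalent to
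\begin{equation}\label{eq:cauchy}
 h=(1,0,0)+\sum_p(hN_p)_-,
\end{equation}
where the subscript denotes the principal part of the Laurent series on $\partial\Delta_p$.

We use the norm of absolutely convergent Laurent series on the three circles.
The scaling rule of Lemma~\ref{lem:okubo} gives $G_p-I=O(\delta^3)$, and the terms with $j\geq2$ are $O(\delta^8)$.
So (\ref{eq:cauchy}) has a unique solution $h=(1,0,0)+O(\delta^3)$, holomorphic in $(u,b_\pm)$.
Let $\kappa_l$ be the coefficient of $1/z$ in $h_l$ at $\infty$.
For $l=2,3$, equation (\ref{eq:cauchy}) gives
\[
 \kappa_l=\sum_p\frac{d_{p,1}(p)}{d_{p,l}(p)}\,(G_p^{(1)})_{1l}+O(\delta^6).
\]
The entries here are the flat coordinates of the three models.
By Lemma~\ref{lem:models}(ii), there are nonzero constants $\gamma,\gamma_0,\gamma_\pm$ with
\begin{align*}
 \delta^{-4}\kappa_2&=\gamma\,t_2(u)+O(\delta^2),\\
 \delta^{-3}\kappa_3&=\gamma_0t_3(u)+\gamma_+b_++\gamma_-b_-+O(\delta^3).
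\end{align*}
The leading terms vanish at the symmetric configuration $u$, for suitable $b_\pm\neq0$.
They define a submersion there, by Lemmas~\ref{lem:models}(i) and~\ref{lem:okubo}(ii).
So for all small $\delta$ the equations $\kappa_2=\kappa_3=0$ have a solution nearby.
It satisfies (\ref{eq:decay}) and gives a point of $\cZ$.

As $\delta\to0$, the curves $X$ degenerate to an admissible cover having $X_0$ as a component.
Both $X$ and $X_0$ have genus eight, so the stable limit is $X_0$.
On the corresponding ten sheets outside the discs, $\omega$ tends to a nonzero multiple of $\omega_0$.
Hence the forms converge in the Hodge bundle, and rescaling $\Omega$ finishes the proof.
\end{proof}

\begin{theorem}\label{thm:H3}
The $\GL$-orbit closure of the unfolding of the $(3,4,13)$ triangle is a four-dimensional invariant subvariety of $\mathcal{H}_8(12,2)$.
\end{theorem}

\begin{proof}
The space $\cZ$ has finitely many components.
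By Proposition~\ref{prop:glue}, $(X_0,\omega_0)$ lies in one of the varieties $\cN$ of Theorem~\ref{thm:criterion}.
Appendix~\ref{app:cyl} exhibits two parallel cylinders on it with incommensurable moduli.
By (F2) its orbit is not closed, so it is dense in $\cN$.
\end{proof}

\appendix
\section{Invariants of the Weyl group of type $F_4$}\label{app:inv}

We prove Lemma~\ref{lem:inv}.
It is a form of V. Arnold's description of the orbit space by a boundary singularity \cite{Ar}.

The polynomial $g$ is Ferrari's resolvent of $\prod(y-y_k)$, so
\begin{align*}
 g&=\xi^3-p_2\xi^2+(p_1p_3-4p_4)\xi-(p_3^2+p_1^2p_4-4p_2p_4),\\
 f&=(\xi^2-4p_4)(\xi-p_2+\tfrac14p_1^2).
\end{align*}
Hence $f-g=\ell^2$, and the triple is invariant under the group $W(B_4)$ of signed permutations.
The group $W$ is generated by $W(B_4)$ and the reflection $x\mapsto x'$, where
\begin{align*}
 2x'_1&=x_1+x_2+x_3+x_4,& 2x'_2&=x_1+x_2-x_3-x_4,\\
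 2x'_3&=x_1-x_2+x_3-x_4,& 2x'_4&=x_1-x_2-x_3+x_4.
\end{align*}
This reflection fixes $p_1$ and $b_1-a_1=(x_1x_2-x_3x_4)^2$.
By symmetry it fixes each $b_j-a_1$.
It interchanges
\[
 a_1-a_2=4x_1x_2x_3x_4\quad\text{and}\quad a_1-a_3=4x'_1x'_2x'_3x'_4 .
\]
So it preserves the triple up to translation.
The statement on reflections is clear for a sign change and for a transposition of coordinates, and follows in general by conjugation.
The last display and $b_1-b_2=(x_1^2-x_4^2)(x_2^2-x_3^2)$ show that, up to constants, $\mathrm{disc}\,f$ is the product of the short roots and $\mathrm{disc}\,g$ is the product of the long roots.

Given a triple in $\mathcal{B}$, choose a root $a_3$ of $f$ and translate so that the other two have sum zero.
Then $\ell$ determines $p_1$ and $p_3$, and $f$ determines $p_2$ and $p_4$.
So a triple with a chosen root corresponds to exactly one $W(B_4)$-orbit.
As $W$ permutes the $a_i$ transitively, $V/W\to\mathcal{B}$ is bijective, hence an isomorphism.

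\section{Two cylinders on the unfolding of the $(3,4,13)$ triangle}\label{app:cyl}

Angles are in degrees, so those of the triangle are $27$, $36$ and $117$.
Cut each of the forty triangles of the unfolding along the altitude from its obtuse vertex.
The pieces form four regular pentagons and a $20$-gon which winds three times around its centre.
The centre and the vertices are the zeros of $\omega_0$.

Place the vertices of the $20$-gon at distance $1$ and arguments $54k$ modulo $1080$.
Side $k$ joins vertices $k$ and $k+1$.
Its outward normal has argument $\nu_k=54k+27$, and it is glued to the pentagon numbered $k$ modulo $4$.
The distance between adjacent centres is $D=\cos27/\sin36$.

We follow horizontal trajectories to the right, measuring heights from the centre of the $20$-gon.
Inside the $20$-gon, a trajectory stays in one of the six convex sectors with arguments between consecutive multiples of $180$.
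Write $(k,k')$ for a passage which leaves through side $k$, crosses a pentagon, and returns through side $k'$.
It changes the height by $D(\sin\nu_{k'}-\sin\nu_k)$, and it occurs exactly when the new height lies in the range of side $k'$.
It contributes $D(\cos\nu_k-\cos\nu_{k'})$ to the length of a closed trajectory.

Put $a=\sin36-\sin18$ and $b=\cos18-\frac12$.
The changes of height that we need are
\[
\begin{array}{c|cccc}
 \text{passage}&(5,17)&(19,3)&(0,8)&(7,3)\\ \hline
 \text{change}&a&b&\sin54&-\sin54-\frac12
\end{array}
\]
and their negatives for $(12,4)$, $(6,10)$, $(1,9)$ and $(6,2)$, respectively.
Starting on side $5$, the heights in $(-1,-a-b)$ give closed trajectories with itinerary
\[
 (5,17),\ (19,3),\ (6,10),\ (12,4).
\]
The heights in $(-a-b,-\sin36)$ give closed trajectories with itinerary
\[
 (5,17),\ (19,3),\ (0,8),\ (7,3),\ (6,2),\ (1,9),\ (6,10),\ (12,4).
\]
The trajectories at the three endpoints meet zeros of $\omega_0$, so these are two maximal cylinders.
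Their heights are
\[
 h_1=1-a-b,\qquad h_2=\cos18-\cos36,
\]
and their circumferences are
\begin{align*}
 c_1&=2D(\cos9+\cos27+\cos45+\cos63),\\
 c_2&=2D(2\cos9+2\cos27+2\cos45+\cos63+\cos81).
\end{align*}
The product formula for cosines gives $h_1=2h_2\cos18$ and $c_2=2c_1\cos18$.
The ratio of the moduli is therefore $4\cos^218=(5+\sqrt5)/2$, which is irrational.

\begin{thebibliography}{99}

\bibitem{Ap} P. Apisa: Hurwitz--Hecke invariant subvarieties, preprint.

\bibitem{AW} F. Arana-Herrera and A. Wright: The geometry of totally geodesic subvarieties of moduli spaces of Riemann surfaces, preprint.

\bibitem{Ar} V. I. Arnold: Critical points of functions on a manifold with boundary, the simple Lie groups $B_k$, $C_k$, $F_4$ and singularities of evolutes, Russian Math. Surveys {\bf 33} (1978).

\bibitem{AEM} A. Avila, A. Eskin and M. M\"oller: Symplectic and isometric $\mathrm{SL}(2,\R)$-invariant subbundles of the Hodge bundle, J. Reine Angew. Math. {\bf 732} (2017).

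\bibitem{BM} I. Bouw and M. M\"oller: Teichm\"uller curves, triangle groups, and Lyapunov exponents, Ann. of Math. {\bf 172} (2010).

\bibitem{Ca} K. Calta: Veech surfaces and complete periodicity in genus two, J. Amer. Math. Soc. {\bf 17} (2004).

\bibitem{DRW} V. Delecroix, J. R\"uth and A. Wright: A new orbit closure in genus 8?, preprint, 2021.

\bibitem{EFW} A. Eskin, S. Filip and A. Wright: The algebraic hull of the Kontsevich--Zorich cocycle, Ann. of Math. {\bf 188} (2018).

\bibitem{EMMW} A. Eskin, C. McMullen, R. Mukamel and A. Wright: Billiards, quadrilaterals and moduli spaces, J. Amer. Math. Soc. {\bf 33} (2020).

\bibitem{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi: Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space, Ann. of Math. {\bf 182} (2015).

\bibitem{Fi} S. Filip: Splitting mixed Hodge structures over affine invariant manifolds, Ann. of Math. {\bf 183} (2016).

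\bibitem{KMS} M. Kato, T. Mano and J. Sekiguchi: Flat structure on the space of isomonodromic deformations, SIGMA {\bf 16} (2020), 110.

\bibitem{KM} H. Kawakami and T. Mano: Regular flat structure and generalized Okubo system, Comm. Math. Phys. {\bf 369} (2019).

\bibitem{Mc1} C. McMullen: Billiards and Teichm\"uller curves on Hilbert modular surfaces, J. Amer. Math. Soc. {\bf 16} (2003).

\bibitem{Mc2} C. McMullen: Prym varieties and Teichm\"uller curves, Duke Math. J. {\bf 133} (2006).

\bibitem{Mc3} C. McMullen: Billiards and Teichm\"uller curves, Bull. Amer. Math. Soc. {\bf 60} (2023).

\bibitem{MMW} C. McMullen, R. Mukamel and A. Wright: Cubic curves and totally geodesic subvarieties of moduli space, Ann. of Math. {\bf 185} (2017).

\bibitem{Sab} C. Sabbah: {\em Isomonodromic Deformations and Frobenius Manifolds. An Introduction}, Universitext, Springer, 2007.

\bibitem{SW} J. Smillie and B. Weiss: Minimal sets for flows on moduli space, Israel J. Math. {\bf 142} (2004).

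\bibitem{Ve} W. Veech: Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards, Invent. Math. {\bf 97} (1989).

\bibitem{Wr} A. Wright: Totally geodesic submanifolds of Teichm\"uller space, J. Differential Geom. {\bf 115} (2020).

\end{thebibliography}
\end{document}
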